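# Fixed points on continua that separate three-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer a question of Borsuk by constructing a two-dimensional locally connected continuum which separates $\mathbb R^3$ and has the fixed point property. Analogous examples exist in every $\mathbb R^n$ with $n\ge 3$. In $\mathbb R^3$ one further degree of local connectivity reverses the answer. As a consequence, a compact ANR in $\mathbb R^3$ has the fixed point property exactly when it is an absolute retract.

## 1. Introduction

Deciding whether a continuum has the fixed point property is notoriously hard, even in the plane. For planar Peano continua, that is, locally connected ones, the answer goes back to Kuratowski and Borsuk: such a continuum has the property if and only if it does not separate the plane (see [K]). Local connectedness matters here, since the Warsaw circle separates the plane and has the fixed point property.

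In $\mathbb R^3$ one half of this equivalence fails, as Borsuk found an acyclic Peano continuum with a fixed-point-free self-map ([B], see also [M]). The other half is a question attributed to Borsuk in Lewis's problem list [L]: *must a locally connected continuum which separates $\mathbb R^3$ admit a fixed-point-free self-map?* We know of no earlier answer. In this article we give one, and we locate the degree of local connectivity at which it changes.

**Theorem A.** *For every $n\ge 3$ there is an $(n-1)$-dimensional Peano continuum in $\mathbb R^n$ which separates $\mathbb R^n$ and has the fixed point property.*

**Definition 1.1.** A compact metric space is $LC^1$ if for each $\epsilon>0$ there is $\delta>0$ such that, for $i=0,1$, every map of $S^i$ into it with image of diameter less than $\delta$ extends to a map of $D^{i+1}$ with image of diameter less than $\epsilon$.

Locally contractible compacta, and in particular compact ANRs, are $LC^1$.

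**Theorem B.** *An $LC^1$ continuum in $\mathbb R^3$ with the fixed point property is simply connected and does not separate $\mathbb R^3$. In particular, a compact ANR in $\mathbb R^3$ has the fixed point property if and only if it is an absolute retract.*

For polyhedra Theorem B is classical. There one can cancel fixed points simplex by simplex, as in Jiang's theorem [J], from which we borrow the division into surfaces and non-surfaces. Having no triangulation, we use the two-paths theorem of graph theory instead.

Section 2 collects the results we quote. Sections 3 and 4 contain the proofs of Theorems A and B.

The example in $\mathbb R^3$ is easy to picture. Drill two tunnels side by side down through a solid box, one sealed at the top and the other open to the outside. Let them taper as they approach the floor, accumulate on all of it, and wind more and more often around its centre. A singular sphere enclosing the sealed tunnel would have to run between the two tunnels all the way down, and the winding makes this impossible. On the other hand, a fixed-point-free map would produce such a sphere. Tubes tapering onto a continuum were used for a different purpose by Eda, Karimov and Repovš [EKR].

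## 2. Notation and preliminaries

All spaces are metrizable and all maps are continuous. We abbreviate "fixed point property" to FPP, and recall that it passes to retracts. A **domain** is a connected open set; domains in a Peano continuum are arcwise connected. A **graph** in a space is an embedded finite graph.

The following facts can be found in [K] and [W1].

**Theorem 2.1.**

1. *A continuum is Peano if, for every $\epsilon>0$, it is a finite union of continua of diameter less than $\epsilon$. Each point of a Peano continuum has arbitrarily small neighbourhoods which are Peano continua.*
2. *A Peano continuum with an essential map to $S^1$ retracts onto a simple closed curve.*
3. *In a Peano continuum, a nondegenerate connected subset without cut points lies in a true cyclic element. Such an element is a retract and has no cut points.*
4. *If a nondegenerate Peano continuum in $S^2$ has no cut points, its complementary domains are bounded by simple closed curves, and only finitely many have diameter above any given $\epsilon>0$.*

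We need four further results.

**Theorem 2.2** (Claytor [C]). *A Peano continuum which has no cut points and contains no nonplanar graph embeds in $S^2$.*

**Theorem 2.3** (the $n$-arc theorem, see [W2]). *Let $B$ be a domain in a Peano continuum, and suppose that no finite set separates $B$. Then any two disjoint nondegenerate continua in $B$ are joined by $n$ pairwise disjoint arcs in $B$, for every $n$.*

**Theorem 2.4** (Seymour [S], see also Thomassen [T]). *Let $p_1,\dots,p_4$ be distinct vertices of a finite graph which contains no pair of disjoint paths from $p_1$ to $p_2$ and from $p_3$ to $p_4$. Then there are disjoint, mutually nonadjacent vertex sets $A_1,\dots,A_l$, containing no $p_i$ and each having at most three outside neighbours, such that deleting each $A_j$ and joining its neighbours pairwise by edges yields a planar graph.*

**Theorem 2.5** (Howie [H], see also [BRW]). *The fundamental group of a compact orientable irreducible $3$-manifold with positive first Betti number is locally indicable: each nontrivial finitely generated subgroup maps onto $\mathbb Z$.*

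Two elementary lemmas will be used repeatedly.

**Lemma 2.6.** *Let $\Gamma$ be a graph and $\alpha$ an arc in an open set $W$. There is an arc $\alpha'\subseteq W$ with the same endpoints such that $\Gamma\cup\alpha'$ is a graph.*

*Proof.* Choose a compact subgraph $\Gamma_0\subseteq\Gamma\cap W$ containing $\alpha\cap\Gamma$. Travel along $\alpha$. On meeting a component of $\Gamma_0$, move inside it to the last point of $\alpha$ in that component, and continue. This happens only finitely often. ∎

**Lemma 2.7.** *Let $X\subseteq\mathbb R^n$ be compact, let $f:X\to X$ be fixed-point-free, and let $a\in X$. Suppose that $f(a)$ has arbitrarily small compact neighbourhoods in $X$ which are absolute retracts. Then there is $\delta>0$ with the following property. If $P\subseteq\mathbb R^n$ is a compact ANR, $P\setminus X$ lies within $\delta$ of $a$, and $r:X\to P$ moves points less than $\delta$, then there is a map $F:P\to X$ such that $rF$ has Lefschetz number $0$.*

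*Proof.* Let $f$ move every point at least $\epsilon>0$. Choose an absolute retract neighbourhood $V$ of $f(a)$ of diameter less than $\epsilon/3$. Choose $\delta<\epsilon/3$ so that $f(X\cap D)\subseteq V$, where $D$ is the closed $\delta$-ball about $a$. Put $F=f$ on $P\cap X$ and extend over $P\cap D$ with values in $V$. Then $F$ moves every point more than $\epsilon/3$, so $rF$ has no fixed point. The Lefschetz theorem finishes the proof. ∎

## 3. Proof of Theorem A

We begin with $n=3$, which is the main case. Identify $\mathbb R^3$ with $\mathbb C\times\mathbb R$ and call the second coordinate the height. Put $\|w\|=\max(|\operatorname{Re}w|,|\operatorname{Im}w|)$ and $Q=\{w:\|w\|\le1\}$. For $k\ge0$ let $z_k=2^{-k}/100$ and $I_k=[z_{k+1},z_k]$, and let $\mathcal Q_k$ be the subdivision of $Q$ into $4^k$ congruent closed squares.

**Construction 3.1.** Choose $c:(0,z_0]\to Q$, piecewise linear on each $I_k$ and with $c(z_k)=0$, satisfying two conditions.

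(i) On $I_k$ we have $\|c\|\le1-2^{-k}$, and in the interior of $I_k$ the path $c$ visits the centre of every square of $\mathcal Q_k$.

(ii) For $k\ge1$ the interior of $I_k$ contains a closed interval $J_k$ on which $c$ moves in three stages: monotonically along the real axis from $0$ to $1/2$, then $k$ times counterclockwise around $\{\|w\|=1/2\}$, then monotonically along the real axis back to $0$.

The square $N(z)=\{w:\|w-c(z)\|\le2z\}$ lies in the interior of $Q$. Its interior contains the disjoint closures of the two open squares
$$T_\pm(z)=\{w:\|w-(c(z)\pm z)\|<z/2\}.$$
Define
$$U_+=\{(w,z):0<z<z_1,\ w\in T_+(z)\},\qquad U_-=\{(w,z):0<z\le z_0,\ w\in T_-(z)\},$$
$$Y=(Q\times[0,z_0])\setminus(U_+\cup U_-),\qquad L=Q\times\{0\}.$$

The set $Y$ is compact, and its part of height at least $t$ is a polyhedron for each $t>0$. The tunnel $U_+$ is a bounded component of $\mathbb R^3\setminus Y$, while $U_-$ lies in the unbounded component.

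**Lemma 3.2.** *$Y$ is a Peano continuum.*

*Proof.* A compact space which maps onto an interval with connected fibres is connected. Applied to the height, this shows that $Y$ is connected.

For $R\in\mathcal Q_k$ let $Y_R$ consist of those $(w,z)\in Y$ with $z\le z_k$ for which either $w\in R$, or $z>0$, $w\in N(z)$ and $N(z)\cap R\ne\emptyset$. This set is compact. Each horizontal slice is either $R$, or $R\cup N(z)$ with the tunnel squares removed from the interior of $N(z)$. Thus the slices are connected and $Y_R$ is a continuum.

The diameters of the $Y_R$ tend to $0$ uniformly as $k\to\infty$. For fixed $k$ they cover the part of $Y$ up to height $z_k$, and the part from that height upward is a polyhedron. Theorem 2.1(1) applies. ∎

**Lemma 3.3.** *Let $\omega$ be a closed $1$-form on a compact smooth surface $\Sigma\subseteq S^2$. The integrals of $\omega$ over any family of pairwise disjoint, properly embedded smooth arcs are bounded.*

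*Proof.* Let $C=\int_{\partial\Sigma}|\omega|$. A simple closed curve in $\Sigma$ is homologous to a signed sum of distinct boundary circles, so its integral has modulus at most $C$. An arc with both ends on one boundary circle closes up along that circle, so its integral has modulus at most $2C$. Two disjoint arcs running from one boundary circle to another close up together, so their integrals differ by at most $2C$. There are only finitely many pairs of boundary circles. ∎

**Proposition 3.4.** *Every map $F:S^2\to Y$ has winding number $0$ about the points of $U_+$.*

*Proof.* Suppose this winding number is $d\ne0$. The winding number about points of $U_-$ is $0$. For $k\ge1$ consider the ribbon
$$R_k=\{(c(z)+\sigma z,z):z\in J_k,\ -1\le\sigma\le1\}.$$
Its sides $\sigma=\pm1$ lie in $U_\pm$, so $F$ misses them. Extend $c|J_k$ by zero to $c_k:\mathbb R\to\mathbb C$. The homeomorphism $(w,z)\mapsto(w-c_k(z),z)$ turns $R_k$ into a flat trapezoid.

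In these coordinates approximate $F$ closely by a smooth map $F_k$ transverse to the trapezoid and to its two horizontal sides. Then $F_k^{-1}(R_k)$ is a compact oriented $1$-manifold whose boundary lies over the horizontal sides. Each of those sides runs from $U_-$ to $U_+$, so the signed number of boundary points over it is $\pm d$. Hence some component $\alpha_k$ is an arc running from the bottom side to the top side. Let $\tau_k:\alpha_k\to J_k$ be the height of $F_k$.

Take $F_k$ within $1/200$ of $F$, and so close that the heights of $F(\alpha_k)$ lie in the interior of $I_k$. The arcs $\alpha_k$ are then pairwise disjoint. Fix one smooth map $G:S^2\to\mathbb C$ within $1/100$ of the first coordinate of $F$. Since $z_k\le 1/200$, we have
$$|G-c\circ\tau_k|\le1/50\quad\text{on }\alpha_k\text{, for every }k\ge1.$$
Choose a regular value $\rho\in(1/5,1/4)$ of $|G|$. Put $\Sigma=\{|G|\ge\rho\}$ and $\omega=d(\arg G)$.

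Where $\tau_k$ lies in the second stage of (ii), we have $|G|>\rho$. So $\alpha_k\cap\{|G|\le\rho\}$ splits into two disjoint compact sets, belonging to the first and third stages, and each contains one end of $\alpha_k$. Let $\beta_k$ be a subarc from the first set to the second whose interior meets neither. It is properly embedded in $\Sigma$.

On $\beta_k$ we have $|c\circ\tau_k|>1/50$, so the arguments of $G$ and $c\circ\tau_k$ differ by less than $\pi/2$. On the interior of $J_k$ there is a continuous branch of $\arg c$, equal to $0$ in the first stage and $2\pi k$ in the third. Therefore
$$\Big|\int_{\beta_k}\omega-2\pi k\Big|<\pi,$$
contradicting Lemma 3.3. ∎

**Proposition 3.5.** *$Y$ has the FPP.*

*Proof.* Suppose $f:Y\to Y$ is fixed-point-free. By Brouwer's theorem there is $a\in L$ with $f(a)\notin L$. Near $f(a)$ the space $Y$ is a polyhedron, so Lemma 2.7 provides $\delta$.

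By (i) there is $t<\min(\delta,z_1)$ such that $N(t)\times\{t\}$ lies within $\delta$ of $a$. Put
$$P=\{(w,z)\in Y:z\ge t\}\cup(Q\times\{t\}),\qquad r(w,z)=(w,\max(z,t)).$$
Lemma 2.7 gives $F:P\to Y$ such that $rF$ has Lefschetz number $0$.

The polyhedron $P$ is a box with one dent and one cavity. Both components of its complement in $S^3$ are contractible, so $P$ has the homology of $S^2$. The boundary sphere $S$ of the cavity generates $H_2(P)$, and this group is detected by the winding number about a point $u$ of the cavity.

By Proposition 3.4, $F|S$ has winding number $0$ about $u$. So does $rF|S$, because the vertical homotopy between them moves points only at heights at most $t$. Thus $rF$ vanishes on $H_2(P)$ and has Lefschetz number $1$, a contradiction. ∎

**Lemma 3.6.** *$Y$ deformation retracts onto a two-dimensional subset $X$.*

*Proof.* Call the sets $R\times I_k$ with $R\in\mathcal Q_k$ blocks. Triangulate $Q\times(0,z_0]$ locally finitely so that the blocks and $Y\setminus L$ are subcomplexes. By (i), the tunnel $U_-$ meets the interior of every block, so every block has a $3$-simplex not belonging to $Y$.

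As long as a $3$-simplex of $Y$ remains in a block, some remaining one shares a $2$-face with an absent $3$-simplex of that block, and we collapse it from this face. Finitely many collapses remove all $3$-simplices of the block and fix the part of $Y$ on its boundary.

Do this in all blocks simultaneously and fix $L$. The deformation is continuous at $L$ because the diameters of the blocks tend to $0$. The result is the union of $L$ and countably many simplices of dimension at most two. ∎

As a retract of $Y$, the space $X$ is a Peano continuum with the FPP. It has the same Čech cohomology as $Y$, so it separates $\mathbb R^3$ by Alexander duality. This proves Theorem A for $n=3$.

Now let $n\ge4$, and let $W$ be a closed tubular neighbourhood of a smooth $\mathbb{RP}^2\subseteq\mathbb R^n$. As $W$ is rationally acyclic, $M=\partial W$ is a rational homology sphere. It fibres over $\mathbb{RP}^2$ with connected fibre, so $b=\dim H_1(M;\mathbb Z/2)>0$.

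Place disjoint copies $W_1,W_2,\dots$ of $W$ in balls shrinking to a point $p$. Join consecutive copies by disjoint $1$-handles which also shrink to $p$. The frontier $X$ of the union consists of $p$ and the infinite connected sum $M\#M\#\cdots$. It is an $(n-1)$-dimensional Peano continuum separating $\mathbb R^n$.

Cutting $X$ at the $k$th handle and capping with the cocore disc $\Delta_k$ gives the connected sum $M_k$ of $k$ copies of $M$. By Tietze's theorem there is a map $r_k:X\to M_k$ which fixes the retained part and sends the tail into $\Delta_k$.

Suppose $f:X\to X$ is fixed-point-free. Then $f(p)$ is a manifold point. For large $k$, Lemma 2.7 gives $F:M_k\to X$ such that $r_kF$ has Lefschetz number $0$, and hence degree $\pm1$.

The map $r_{k+1}F:M_k\to M_{k+1}$ also has degree $\pm1$, since the two maps agree over a small ball in the first summand. It is therefore onto on $H_1(-;\mathbb Z/2)$. This is impossible, as the dimensions of these groups are $kb$ and $(k+1)b$. Theorem A is proved.

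## 4. The proof of Theorem B

For convenience we repeat the statement.

**Theorem B.** *An $LC^1$ continuum in $\mathbb R^3$ with the fixed point property is simply connected and does not separate $\mathbb R^3$. In particular, a compact ANR in $\mathbb R^3$ has the fixed point property if and only if it is an absolute retract.*

The argument has three steps. Proposition 4.1 finds the singular sphere that was missing in Section 3. Proposition 4.5 replaces its equator by a simple closed curve. Proposition 4.6 turns that curve into a fixed-point-free map.

**Proposition 4.1.** *Let $X\subseteq\mathbb R^3$ be an $LC^1$ continuum with the FPP. Then $X$ is simply connected. If $u$ lies in a bounded component of $\mathbb R^3\setminus X$, some map $S^2\to X$ has winding number $1$ about $u$.*

*Proof.* Let $N$ be a thin, finely triangulated, compact connected $3$-manifold neighbourhood of $X$, with a base vertex in $X$. Send each vertex to a nearest point of $X$. By $LC^1$ this extends to a map $\rho:N^{(2)}\to X$ moving points as little as we please. Sufficiently close loops in $X$ are homotopic, so $\rho$ exhibits $\pi_1(X)$ as a retract of $\pi_1(N)$.

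The prime summands of $N$ embed in $S^3$. Each is therefore simply connected, or irreducible with a boundary component of positive genus and hence with positive first Betti number. By Theorem 2.5 and the Kurosh subgroup theorem, $\pi_1(N)$ is locally indicable.

If the finitely generated group $\pi_1(X)$ were nontrivial, it would thus map onto $\mathbb Z$. The composite $\pi_1(N)\to\pi_1(X)\to\mathbb Z$ would be induced by a map $N\to S^1$ essential on $X$. By Theorem 2.1(2) this contradicts the FPP.

Finally, $N$ carries a simplicial $2$-cycle with winding number $1$ about $u$. Its image under $\rho$ has the same winding number, and is represented by a sphere by the Hurewicz theorem. ∎

**Through Proposition 4.5, $X$ is a nondegenerate $LC^1$ continuum in which no point separates a domain.** No finite set then separates a domain, so Theorem 2.3 is available. Call $q\in X$ a **crossing point** if each neighbourhood of $q$ contains a nonplanar graph.

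**Lemma 4.2.** *If $X$ has no crossing point, it is a surface, possibly with boundary. If $q$ is a crossing point and $B\ni q$ is a domain, then $B\setminus\{q\}$ contains a nonplanar graph.*

*Proof.* Suppose there is no crossing point, and let $x\in X$. Take a Peano neighbourhood of $x$ containing no nonplanar graph. A small domain about $x$ lies in one of its true cyclic elements $D$. By Theorem 2.2 we may regard $D$ as a subset of $S^2$, and Theorem 2.1(4) applies.

The boundary of a very small complementary domain near $x$ would contract in a small subset of $D$, which is impossible. So some neighbourhood of $x$ in $S^2$ meets only those complementary domains which have $x$ on their boundary. If there were two of these, arcs entering them from $x$ would show that $x$ separates a small domain of $D$. Hence there is at most one, and $D$ is a surface near $x$ by the Schoenflies theorem.

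For the second claim, let $K\subseteq B$ be a nonplanar graph through $q$. Choose a small closed star $Z$ about $q$ in $K$, and a domain $W\subseteq B$ about $q$ with $W\cap K\subseteq Z$. Delete a smaller open star whose closure lies in $W$, and reconnect its ends in $W\setminus\{q\}$ using Lemma 2.6. The new graph misses $q$. Contracting the new arcs together with the remainder of $Z$ gives back $K$, so it is nonplanar. ∎

A **port** of a domain $B$ is a point outside $B$ which is an endpoint of an arc otherwise contained in $B$. A **crosscut** is an arc joining two ports and otherwise contained in $B$.

**Lemma 4.3.** *Let $p_1,\dots,p_4$ be distinct ports of a domain $B$ which contains a nonplanar graph. Then there are disjoint crosscuts from $p_1$ to $p_2$ and from $p_3$ to $p_4$.*

*Proof.* Let $K\subseteq B$ be a subdivided $K_5$ or $K_{3,3}$. Choose disjoint arcs $\lambda_i$ entering $B$ from $p_i$ and missing $K$. Join each $\lambda_i\cap B$ to each branch vertex $v$ of $K$ by an arc in $B$ missing the other branch vertices. Choose disjoint closed stars $Z_v\subseteq K$ so small that the arcs to $v$ miss all the other stars.

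For each $i$ and $v$, Theorem 2.3 now gives four disjoint arcs in $B$ from $\lambda_i$ to $Z_v$ which miss the other stars. By Lemma 2.6 we may assume that all these arcs, together with $K$ and the $\lambda_i$, form a graph. Contract each $Z_v$ to the vertex $v$. Disjoint paths in the contracted graph lift to disjoint paths, so it suffices to find them there.

If they do not exist, take sets $A_j$ as in Theorem 2.4. Suppose a branch vertex $v$ lies in $A_j$. The at most three outside neighbours of $A_j$ miss some $\lambda_i$, and they miss one of the four paths from that $\lambda_i$ to $v$. This forces $p_i\in A_j$, which is false.

So no $A_j$ contains a branch vertex. Replace each passage of $K$ through an $A_j$ by the new edge joining its ends. This gives a subdivided $K_5$ or $K_{3,3}$ in a planar graph, a contradiction. ∎

The next lemma shows that one crossing point can be used any number of times.

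**Lemma 4.4.** *Let $B$ be a domain containing a crossing point $q$, and let $s,t,p_1,\dots,p_j$ be distinct ports. There is a crosscut $C$ from $s$ to $t$, missing $q$, such that every $p_i$ is a port of the component of $B\setminus C$ containing $q$. Consequently, any pairing of finitely many distinct ports is realized by disjoint crosscuts.*

*Proof.* We induct on $j$. For $j=0$ take any crosscut of $B\setminus\{q\}$ from $s$ to $t$. For $j=1$ apply Lemmas 4.2 and 4.3 to $B\setminus\{q\}$ and the pairs $(s,t)$, $(p_1,q)$.

Let $j\ge2$. There is a crosscut $D$ from $p_1$ to $p_2$, missing $q$, and a component $B'$ of $B\setminus D$ having $s$ and $t$ as ports. For $j=2$ this follows from Lemma 4.3 in $B\setminus\{q\}$. For $j>2$ it follows from the case $j=2$, which also ensures $q\in B'$. The set $B\setminus B'$ is connected, since every component of $B\setminus D$ has a frontier point on $D\cap B$.

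If $q\notin B'$, then $j=2$ and any crosscut of $B'$ from $s$ to $t$ will do.

If $q\in B'$, choose a port $p'\in D\cap B$ of $B'$ by following an arc in $B$ from $q$ until it first meets $D$. Apply the induction hypothesis in $B'$ to $s,t$, the port $p'$, and those of $p_3,\dots,p_j$ which are ports of $B'$. Let $C$ be the resulting crosscut.

The component of $B\setminus C$ containing $q$ contains $p'$, and hence all of $B\setminus B'$. So it has $p_1$ and $p_2$ as ports. Each remaining $p_i$ is a port either of $B'$ or of another component of $B\setminus D$, and in both cases it is a port of the required component.

For the last assertion, join one pair in this way and continue in the component containing $q$. ∎

**Proposition 4.5.** *If a domain $O\subseteq X$ contains a crossing point $q$, every essential loop in $O$ is freely homotopic in $O$ to a simple closed curve.*

*Proof.* Every tree in $O$ has an open neighbourhood whose loops are null-homotopic in $O$. Indeed, the tree lifts to the universal cover, and the covering map is injective near the lift.

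By $LC^1$ and Lemma 2.6, the given loop is homotopic to an edge loop in a connected simplicial graph $\Gamma\subseteq O$ having $q$ as a vertex. Delete an open middle interval from each edge $e$ outside a maximal tree, leaving two stubs. What remains is a tree $T$.

Around the closed middle intervals choose disjoint thin domains, each meeting $\Gamma$ only in its own edge $e$ and lying in a neighbourhood of $e$ as above. By Theorem 2.3, each contains arbitrarily many disjoint arcs between the two stubs. Shorten these so that only their endpoints lie on $T$.

Use a different such arc for each passage of the loop through a deleted interval. The loop is then homotopic to $\alpha_1t_1\cdots\alpha_mt_m$, where the $\alpha_i$ are disjoint arcs meeting $T$ only at their ends and the $t_i$ are paths in $T$.

Choose a closed subarc $\mu_i$ in the interior of each $\alpha_i$. Removing the interiors of the $\mu_i$ from $T\cup\bigcup\alpha_i$ leaves a tree $T'$. Let $W$ be an open neighbourhood of $T'$ whose loops are null-homotopic in $O$. Let $B$ be the component of $W\setminus\bigcup\mu_i$ containing $T$.

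The endpoints of the $\mu_i$ are ports of $B$, and $q\in B$. By Lemma 4.4 there are disjoint crosscuts joining the end of each $\mu_i$ to the start of $\mu_{i+1}$, with indices modulo $m$. Together with the $\mu_i$ they form a simple closed curve. Each crosscut lies in $W$, so it is homotopic in $O$, relative to its ends, to the corresponding path in $T'$. ∎

**Proposition 4.6.** *Let $A_+,A_-$ be disjoint closed subsets of a compact space $X$, and let $J\subseteq X\setminus(A_+\cup A_-)$ be a simple closed curve. Suppose that $J$ is null-homotopic in both $X\setminus A_+$ and $X\setminus A_-$, and that some map $\theta:X\setminus(A_+\cup A_-)\to S^1$ has degree $\pm1$ on $J$. Then $X$ does not have the FPP.*

*Proof.* Choose a homeomorphism $j:S^1\to J$ with $\theta j$ of degree $1$, and extensions $j_\pm:D^2\to X\setminus A_\pm$. Take disjoint closed neighbourhoods $V_\pm$ of $A_\pm$ with $V_\pm\cap j_\pm(D^2)=\emptyset$. Put $Z=X\setminus\operatorname{int}(V_+\cup V_-)$.

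By the homotopy extension theorem, applied to $\theta|Z$, the map $x\mapsto-j^{-1}(x)$ on $J$ extends to $\phi:Z\to S^1$. By Tietze's theorem, $\phi|Z\cap V_\pm$ extends to $\phi_\pm:V_\pm\to D^2$. Define
$$f=j\phi\ \text{ on }Z,\qquad f=j_\pm\phi_\pm\ \text{ on }V_\pm.$$
These maps agree on the overlaps. The set $f(V_\pm)$ misses $V_\pm$. A fixed point in $Z$ would lie on $J$, where $f$ is a half-turn. So $f$ has no fixed point. ∎

*Proof of Theorem B.* Let $X\subseteq\mathbb R^3$ be an $LC^1$ continuum with the FPP. It is simply connected by Proposition 4.1. Suppose it separates a point $u$ from infinity.

Take a minimal closed subset separating $u$ from infinity. By the Mayer–Vietoris sequence for complements in $S^3$, it is not a union of two proper closed subsets meeting in at most one point. So it is connected and has no cut points, and it lies in a true cyclic element of $X$. That element is a retract, hence is $LC^1$, is simply connected and has the FPP. We replace $X$ by it.

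For a domain $W$ and $x\in W$, the Mayer–Vietoris sequence of $X=W\cup(X\setminus\{x\})$ now shows that $W\setminus\{x\}$ is connected. Thus Lemma 4.2 and Proposition 4.5 apply.

Let $g:X\to S^2$ be radial projection from $u$ to the unit sphere. Proposition 4.1 gives $s:S^2\to X$ with $\deg(gs)=1$. If $X$ had no crossing point, it would be a simply connected compact surface with $H_2(X)\ne0$. It would then be a sphere, which lacks the FPP. So $X$ has a crossing point $q$.

Triangulate the domain of $s$ finely. Using Lemma 2.6 and $LC^1$, change $s$ slightly so that it maps the $1$-skeleton into a connected graph $\Gamma$, with $gs(\sigma)$ of diameter less than $1$ for each triangle $\sigma$. Enlarge $\Gamma$ to a connected graph containing $q$. Perturb $g$ by less than $1/4$ so that $g(\Gamma)$ misses the poles $e_\pm$. We still have $\deg(gs)=1$.

Put $A_\pm=g^{-1}(e_\pm)$, and let $\theta$ be the longitude of $g$ on $X\setminus(A_+\cup A_-)$. The compact sets $s^{-1}(A_\pm)$ miss the $1$-skeleton, and no triangle meets both. Enclose their parts in the various triangles in the interiors of disjoint closed discs missing the $1$-skeleton. Choose a simple closed curve $\gamma$ outside these discs which separates the discs belonging to $A_+$ from those belonging to $A_-$.

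The two sides of $\gamma$ contract the loop $s|\gamma$ in $X\setminus A_+$ and in $X\setminus A_-$. By naturality of the Mayer–Vietoris sequence, $\theta s|\gamma$ has degree $\pm\deg(gs)=\pm1$.

The complement of the discs is connected and contains the $1$-skeleton. Hence $s(\gamma)$ lies in the same component $O$ of $X\setminus(A_+\cup A_-)$ as $\Gamma$ and $q$. By Proposition 4.5, the loop $s|\gamma$ is homotopic in $O$ to a simple closed curve. This curve satisfies the hypotheses of Proposition 4.6, contradicting the FPP. So the original continuum does not separate $\mathbb R^3$.

Finally, a compact ANR in $\mathbb R^3$ with the FPP is connected and $LC^1$, so it is simply connected and does not separate. By Alexander duality its cohomology vanishes in all positive degrees. Its homology is finitely generated, so it is acyclic. It is therefore contractible, and hence an absolute retract. Conversely, every compact absolute retract has the FPP. ∎
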